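\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate,a4wide}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{f}[thm]{Fact}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\B}{\mathrm{B}}
\newcommand{\A}{\mathrm{A}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Hc}{\check{\mathrm{H}}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\wt}{\widetilde}

\title{Cohomology and invertible elements of Fourier--Stieltjes algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the \v{C}ech cohomology of the Gelfand space of the Fourier--Stieltjes algebra $\B(G)$ for every locally compact group $G$. It is a direct sum of compactly supported cohomology groups of locally compact completions of open subgroups of $G$. The summands are indexed by the critical points of the Gelfand space, which we classify. This extends J.~L.~Taylor's theorems on measure algebras to all non-commutative groups. In degree zero the result gives Host's idempotent theorem. In degree one it describes the invertible elements of $\B(G)$: each of them is an exponential multiplied by finitely many explicit factors, built from homomorphisms of open subgroups into the circle or the line.
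\end{abstract}
\maketitle

\section{Introduction}

This article concerns the Gelfand space of the Fourier--Stieltjes algebra of an arbitrary locally compact group. Our statements are modelled on the theory of measure algebras, so we recall the relevant part of that theory first.

\subsection{Overview of the subject}
A measure on the real line whose Fourier transform is bounded away from zero need not be invertible. This is the \textbf{Wiener--Pitt phenomenon} \cite{wp}. It shows that the Gelfand space of a measure algebra is much larger than the closure of the dual group, and no workable list of its points is known. Nevertheless, J.~L.~Taylor determined its cohomology \cite{t1,t2,t3}. He singled out certain idempotent characters, the \textbf{critical points}, and proved two theorems about them. First, they correspond to the locally compact group topologies finer than the given one. Second, they carry all the cohomology of the Gelfand space. In degree zero this yields the idempotent theorem of P.~Cohen \cite{c}. In degree one it yields a factorisation of invertible measures. For example, the transform of an invertible measure on $\mathbb{R}$ always has the form
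\[
t\mapsto e^{\widehat{\nu}(t)}\,e^{ict}\Big(\frac{t-i}{t+i}\Big)^{k},\qquad \nu\in\mathrm{M}(\mathbb{R}),\ c\in\mathbb{R},\ k\in\mathbb{Z}.
\]

For a general locally compact group $G$ the role of the measure algebra is played by the algebra $\B(G)$ of P.~Eymard \cite{ey}. M.~E.~Walter \cite{w1,w2} began the transfer of Taylor's theory. He showed that the Gelfand space $\triangle(\B(G))$ is a semigroup of operators closed under polar decomposition, and he considered critical points in this setting. The idempotents of $\B(G)$ were found by B.~Host \cite{ho}. The Gelfand space itself is known for special groups, for instance for connected semisimple Lie groups with finite centre, by the work of M.~Cowling \cite{cow}. The subalgebra generated by the Fourier algebras of locally compact completions of $G$, called the \textbf{spine}, was introduced by M.~Ilie and N.~Spronk \cite{is}; see \cite{sst} for recent developments. Our starting point is the paper of P.~Ohrysko and M.~Wasilewski \cite{ow}. They showed that the Abelian pathologies, including the Wiener--Pitt phenomenon, persist in every discrete group with an infinite Abelian subgroup, and they examined how much of the Abelian theory survives.

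We prove that both of Taylor's theorems survive for every locally compact group. To our knowledge, Host's theorem was the only part of them available in this generality. There are two obstacles. Taylor's arguments take place on the dual group, which is no longer available, and the idempotent characters need not be central. Because of the second point, completions of $G$ itself do not suffice, and we need the following notion.

\begin{de}
A \textbf{local completion} of $G$ is a continuous homomorphism $\eta\colon K\to H$ with dense range, where $K$ is an open subgroup of $G$ and $H$ is a locally compact group. Two local completions $\eta,\eta'$ are \textbf{equivalent} if, for compact neighbourhoods $U,U'$ of the identity in their targets, each of the sets $\eta^{-1}(U)$, $\eta'^{-1}(U')$ is covered by finitely many right translates of the other.
\end{de}
Since the ranges are dense, the choice of $U$ and $U'$ does not matter.

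\subsection{Contents page}
Section \ref{basic} collects the properties of the semigroup $\triangle(\B(G))$ that we need. To each critical point $p$ it attaches an open subgroup $K_p\subset G$, a locally compact group $H_p$ and a homomorphism $\eta_p\colon K_p\to H_p$.

In Section \ref{cohom} we show that the critical points carry the cohomology of $\triangle(\B(G))$, and more generally of each of its closed right ideals (Theorem \ref{top}).

Section \ref{crit} is the analytic part of the paper. A residue formula on a complexified Lie group shows that the Fourier algebra of $H_p$ sits inside $\B(G)$ (Theorem \ref{ac}). It follows that $p\mapsto\eta_p$ is a bijection between critical points and equivalence classes of local completions (Theorem \ref{class}). Together with Section \ref{cohom} this gives our main result (Theorem \ref{main}):
\[
\Hc^n\big(\triangle(\B(G))\big)\simeq\bigoplus_{p\text{ critical}}\ \bigoplus_{K_p\backslash G}\Hc^n_c(H_p)\qquad(n\geq0).
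\]

Section \ref{inv} contains the applications. The principal one is Theorem \ref{fact}: every invertible element of $\B(G)$ equals $e^hf_1\cdots f_m$, where $h\in\B(G)$ and each $f_j$ is a translate of a function which is $1$ outside an open subgroup $K$, and on $K$ is either a character or $(\alpha-i)/(\alpha+i)$ for a continuous homomorphism $\alpha\colon K\to\mathbb{R}$. We also compute the cohomology of the Gelfand space of $\B(G)\cap C_0(G)$.

The last section lists some remarks and questions.

\subsection{Definitions and notation}
Throughout, $G$ is a locally compact group, with no countability assumptions. The algebra $\B(G)$ consists of the coefficients of continuous unitary representations of $G$. It is the predual of the von Neumann algebra $\M=W^*(G)$. We regard $G$ as a group of unitaries in $\M$ and write $f(s)$ for the pairing of $f\in\B(G)$ with $s\in\M$. The normal states of $\M$ are the continuous positive definite functions equal to $1$ at the identity.

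We use the following facts from \cite{ey}. The Fourier algebra $\A(H)$ is the closure of the compactly supported elements of $\B(H)$. It is an ideal and a regular algebra with Gelfand space $H$. Hence a character of $\B(H)$ which does not vanish on $\A(H)$ is the evaluation at a point of $H$. Inversion of the variable is an isometry of $\B(H)$. Composition with a continuous homomorphism is contractive, extension by zero from an open subgroup is isometric, and both operations preserve positive definiteness.

Let $\delta\colon\M\to\M\overline{\otimes}\M$ be the normal $*$-homomorphism with $\delta(g)=g\otimes g$ for $g\in G$. It is dual to the product of $\B(G)$, so
\[
S:=\triangle(\B(G))=\{s\in\M\setminus\{0\}:\delta(s)=s\otimes s\}.
\]
We write $S_+$ for the set of positive operators in $S$, and $\overline{G}$ for the closure of $G$ in $S$. The topology is the weak$^*$ one unless we say otherwise, and `strongly' means $\sigma$-strongly. Three standard observations will be used often. For a normal state $\varphi$ the function $s\mapsto\varphi(ss^*)$ is lower semicontinuous. If $0\leq k_\alpha\leq k$ and $k_\alpha\to k$, then $k_\alpha\to k$ strongly. On the unitary group of a von Neumann algebra the weak$^*$ and strong topologies coincide.

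Finally, $\Hc^n$ is \v{C}ech cohomology with integer coefficients and $\Hc^n_c$ is its compactly supported version. For compact Hausdorff spaces it has the following properties \cite[Chapter 6]{sp}.
\begin{enumerate}[(C1)]
\item $\Hc^n(\bigcap J_\alpha)=\varinjlim\Hc^n(J_\alpha)$ for a downward directed family of compact sets.
\item Any two closed subsets have a Mayer--Vietoris sequence.
\item For closed $J'\subset J$ there is an exact sequence
\[
\Hc^{n-1}(J)\to\Hc^{n-1}(J')\to\Hc^n_c(J\setminus J')\to\Hc^n(J)\to\Hc^n(J').
\]
\item If continuous maps $F_\alpha\colon J\to J'$ converge uniformly to $F$ and $c\in\Hc^n(J')$, then eventually $F_\alpha^*c=F^*c$.
\end{enumerate}
Property (C4) follows from (C1): the two pull-backs of $c$ to $J'\times J'$ agree on the diagonal, hence on a neighbourhood of it.

\section{Basic results}\label{basic}
In this section we study $S$ as a semigroup of operators. The first two parts of the next statement go back to Walter \cite{w1,w2}.

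\begin{f}\label{semi}
\begin{enumerate}[{\normalfont (i)}]
\item The sets $S$ and $\overline{G}$ are closed under products and adjoints.
\item If $h\in S_+$, then $S$ contains $h^t$ for $t>0$, the support projection of $h$, and the spectral projection of $h$ at $1$.
\item If $s,t\in S$ and $tt^*\leq ss^*$, then $t\in sS$.
\end{enumerate}
\end{f}
\begin{proof}
The equation $\delta(s)=s\otimes s$ is preserved by products, adjoints and powers of positive elements. A product of elements of $S$ is non-zero, because the trivial representation sends each of them to $1$. The claim about $\overline{G}$ follows from separate continuity of multiplication. The two projections in (ii) are the strong limits of $h^t$ as $t\to0$ and as $t\to\infty$.

For (iii), let $e$ be the support of $s^*s$. By the Douglas factorisation lemma there is $x\in\M$ with $t=sx$ and $x=ex$. Both $\delta(x)$ and $x\otimes x$ solve the system $(s\otimes s)y=t\otimes t$, $y=(e\otimes e)y$, which has at most one solution. Thus $x\in S$.
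\end{proof}

\begin{lem}\label{least}
Let $\Sigma\subset S_+$ be non-empty and strongly closed, and suppose that $klk\in\Sigma$ whenever $k,l\in\Sigma$. Then $\Sigma$ has a least element, and this element is a projection.
\end{lem}
\begin{proof}
For $k\in\Sigma$ the powers $k^{3^j}\in\Sigma$ converge strongly to the spectral projection of $k$ at $1$, which lies below $k$. Applying this to $pqp$, we see that $p\wedge q\in\Sigma$ for all projections $p,q\in\Sigma$. So the projections in $\Sigma$ form a decreasing net, and its limit is the least element.
\end{proof}

By an \textbf{ideal} of $S$ we shall always mean a closed, possibly empty, set $J\subset S$ with $JS\subset J$. A non-empty ideal is \textbf{irreducible} if it is not the union of two smaller ideals.

\begin{lem}\label{irred}
Every irreducible ideal has the form $hS$ with $h\in S_+$.
\end{lem}
\begin{proof}
Let $J$ be irreducible. For a normal state $\varphi$ put $m(\varphi)=\sup_{s\in J}\varphi(ss^*)$. For $\varepsilon>0$ the set $\{s\in J:\varphi(ss^*)\leq m(\varphi)-\varepsilon\}$ is a proper subideal of $J$, and finitely many such sets cannot cover $J$. Hence there is a net $s_\alpha\in J$ with $\varphi(s_\alpha s_\alpha^*)\to m(\varphi)$ for every $\varphi$. Then $s_\alpha s_\alpha^*$ converges to some $k\in S_+$, and $ss^*\leq k$ for all $s\in J$. In particular the convergence is strong, so $(s_\alpha s_\alpha^*)^{1/2}\to h:=k^{1/2}$. By Fact \ref{semi}(iii) these square roots belong to $J$, so $h\in J$. The same fact gives $J\subset hS$.
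\end{proof}

\begin{de}
A projection $p\in S$ is a \textbf{critical point} if it is isolated in the set $\{k\in S_+:k\leq p\}$.
\end{de}

For any projection $p\in S$ we put
\[
X_p=\{s\in S:ss^*=p\},\qquad H_p=\{s\in S:ss^*=s^*s=p\},\qquad K_p=\{g\in G:gp=pg\}.
\]
The set $H_p$ is a topological group, being a subgroup of the unitary group of $p\M p$. The map $\eta_p(g)=pg$ is a continuous homomorphism $K_p\to H_p$.

\begin{prop}\label{open}
Let $p$ be a critical point.
\begin{enumerate}[{\normalfont (i)}]
\item The group $H_p$ is open in $pSp$, hence locally compact.
\item For $x\in X_p$ and $s\in pS$ we have $s\in H_px$ if and only if $sx^*\in H_p$. Consequently $H_px$ is open in $pS$ and homeomorphic to $H_p$, and $pS\setminus X_p$ is an ideal.
\item $K_p=\{g\in G:pgp\in H_p\}$, and this subgroup is open.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $s_\alpha\in pSp$ converge to a point of $H_p$. The elements $s_\alpha s_\alpha^*$ and $s_\alpha^*s_\alpha$ lie below $p$, and by lower semicontinuity they converge to $p$. So eventually both are equal to $p$.

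(ii) If $u=sx^*\in H_p$, then $(s-ux)(s-ux)^*=ss^*-p\leq0$, so $s=ux$. The converse is clear. Thus $H_px$ is the preimage of $H_p$ under the continuous map $pS\to pSp$, $s\mapsto sx^*$. It follows that $X_p$ is open in $pS$. If $s\in pS$, $t\in S$ and $st\in X_p$, then $p=stt^*s^*\leq ss^*\leq p$, so $s\in X_p$.

(iii) If $pgp\in H_p$, then (ii) with $x=p$ gives $pg\in H_p$, whence $g^{-1}pg=p$. The converse is clear, and openness follows from (i).
\end{proof}

\section{Cohomology of the Gelfand space}\label{cohom}
We now show that every cohomology class of $S$ is a finite sum of classes coming from the spaces $X_p$. The proof is an induction on the degree, in which all ideals are treated at once.

For $k\in S$ write $L_k(s)=ks$. For a critical point $p$ let $\varepsilon_p$ be the composition
\[
\Hc^n_c(X_p)\longrightarrow\Hc^n(pS)\xrightarrow{\ L_p^*\ }\Hc^n(S).
\]
If $ps\in X_p$, then $p(1-ss^*)p=0$, so $p\leq ss^*$ and $p\in sS$. Therefore $L_p$ maps every ideal $J$ with $p\notin J$ into $pS\setminus X_p$, and the classes in the image of $\varepsilon_p$ vanish on such an ideal. For an arbitrary ideal $J$ define
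\[
\Theta_J\colon\bigoplus_{p\in J\text{ critical}}\Hc^n_c(X_p)\to\Hc^n(J),\qquad\Theta_J\big((a_p)\big)=\sum_p\varepsilon_p(a_p)|_J.
\]
By what we have just seen, restricting $\Theta_J(a)$ to a subideal $J'$ amounts to deleting the components $a_p$ with $p\notin J'$ and applying $\Theta_{J'}$.

As in Taylor's work, critical points arise as least positive characters fixing a given class.

\begin{lem}\label{principal}
Let $h\in S_+$ and $c\in\Hc^n(hS)$. There is a critical point $p\in hS$ such that $c$ is the pull-back of $c|_{pS}$ under $L_p\colon hS\to pS$.
\end{lem}
\begin{proof}
Let $q$ be the support of $h$ and let $P=\{k\in S_+:k\leq q\}$. For $k,l\in P$, $s\in S$ and a normal state $\varphi$ we have
\[
|\varphi(ks)-\varphi(ls)|^2\leq\varphi\big((k-l)^2\big).
\]
So strong convergence in $P$ implies uniform convergence of the maps $L_k\colon qS\to qS$. By (C4), for every $c'\in\Hc^n(qS)$ the function $k\mapsto L_k^*c'$ is locally constant on $P$ in the strong topology. The path $t\mapsto h^t$ is strongly continuous and starts at $q$. Hence every $L_{h^t}$ acts as the identity on $\Hc^n(qS)$.

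The map $L_h\colon qS\to qS$ is a homeomorphism onto $hS$ followed by the inclusion $hS\subset qS$. It follows that restriction from $qS$ to $hS$ is an isomorphism in cohomology. Let $c'\in\Hc^n(qS)$ extend $c$, and put $\Sigma=\{k\in P:L_k^*c'=c'\}$. By Lemma \ref{least} this set has a least element $p$, which is a projection. A net in $S_+$ converging to $p$ from below converges strongly, so it eventually lies in $\Sigma$ and is eventually equal to $p$. Thus $p$ is critical. Since $h^2\in\Sigma$, we have $p\leq h^2$ and so $p\in hS$. It remains to restrict the equality $L_p^*c'=c'$ to $hS$.
\end{proof}

\begin{thm}\label{top}
For every ideal $J\subset S$ the map $\Theta_J$ is an isomorphism in all degrees.
\end{thm}
\begin{proof}
In degree $-1$ all groups are zero. Assume that the theorem holds in degree $n-1$ for all ideals. Then restriction from an ideal to a subideal is surjective in degree $n-1$. By (C3) and (C2) this has two consequences:
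\begin{enumerate}[(a)]
\item the map $\Hc^n_c(X_p)\to\Hc^n(pS)$ is injective for every critical point $p$;
\item if $J_1,J_2$ are ideals, a class in $\Hc^n(J_1\cup J_2)$ which vanishes on $J_1$ and on $J_2$ is zero.
\end{enumerate}

\emph{Injectivity.} Let $a\neq0$ and choose $p$ minimal among the finitely many critical points with $a_p\neq0$. The projections in $pS$ are those below $p$. So the restriction of $\Theta_J(a)$ to $pS$ is the image of $a_p$, which is non-zero by (a).

\emph{Surjectivity.} Suppose that $c\in\Hc^n(J)$ is not in the image of $\Theta_J$. Call a subideal $J'$ \emph{bad} if $c|_{J'}$ is not in the image of $\Theta_{J'}$. The intersection of a chain of bad ideals is bad. Indeed, if $c-\Theta_J(a)$ vanishes on the intersection, then by (C1) it vanishes on a member of the chain. By Zorn's lemma we may therefore assume that no proper subideal of $J$ is bad. Clearly $J\neq\emptyset$.

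Suppose that $J=J_1\cup J_2$ for proper subideals $J_1,J_2$, and write $c|_{J_i}=\Theta_{J_i}(a^i)$. By injectivity of $\Theta_{J_1\cap J_2}$ we have $a^1_p=a^2_p$ for $p\in J_1\cap J_2$. So $a^1$ and $a^2$ are parts of a single family $a$, and (b) gives $c=\Theta_J(a)$. This is impossible, hence $J$ is irreducible.

By Lemmas \ref{irred} and \ref{principal} there is a critical point $p\in J$ with $c=L_p^*(c|_{pS})$. The ideal $pS\setminus X_p$ does not contain $p$, so it is not bad. Thus $c|_{pS}$ differs from a class in the image of $\Theta_{pS}$ by a class vanishing on $pS\setminus X_p$. By (C3) the latter class comes from $\Hc^n_c(X_p)$. Hence $c|_{pS}=\Theta_{pS}(a)$ for some $a$. Since $L_{p'}L_p=L_{p'}$ for every projection $p'\leq p$, we obtain $c=\Theta_J(a)$, a contradiction.
\end{proof}

\section{Critical points}\label{crit}
To use Theorem \ref{top} we have to identify the groups $H_p$. At this stage it is not even clear that $\eta_p$ has dense range. The key is to construct elements of $\B(G)$ whose Gelfand transforms vanish on $pSp\setminus H_p$.

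\subsection{A residue formula}
In this subsection $p$ is a fixed critical point and $H=H_p$. The map $f\mapsto f(p\,\cdot\,p)$ is a unital homomorphism of $\B(G)$ onto the closed subalgebra
\[
N=\{f\in\B(G):f(s)=f(psp)\text{ for all }s\in\M\}=(p\M p)_*.
\]
If finitely many elements of $N$ have no common zero on $pSp$, then they have none on $S$. So they generate the unit ideal of $\B(G)$, and hence of $N$. The formula $(R_xf)(s)=f(sx)$ defines an action of $H$ on $N$ by isometric automorphisms, with norm continuous orbits.

Taylor \cite{t1,t3} produced absolutely continuous measures on $\mathbb{R}^n$ as residues of Laplace transforms. We keep the idea of taking a residue, but we work on a complex neighbourhood of a Lie group and never pass to a dual object. We need three classical results.
\begin{itemize}
\item \emph{The Gleason--Yamabe theorem} \cite{mz}. Every neighbourhood of the identity in a locally compact group contains a compact subgroup $C$ which is normal in an open subgroup $H_1$ such that $H_1/C$ is a connected Lie group.
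\item \emph{Nelson's theorem} \cite{ne}. A strongly continuous representation of a Lie group on a Banach space has a dense subspace of analytic vectors.
\item \emph{The logarithmic residue formula} \cite[Chapter 5]{gh}. Let $f=(f_1,\dots,f_n)$ be holomorphic near a point $z_0$ of an $n$-dimensional complex manifold, with an isolated zero at $z_0$ of multiplicity $m\geq1$. Put
\begin{equation}\label{cf}
\omega(g,f)=c_n\sum_{j=1}^n(-1)^{j-1}g_j\bigwedge_{k\neq j}dg_k\wedge df_1\wedge\dots\wedge df_n,
\end{equation}
where $c_n$ is the Bochner--Martinelli constant. If $u$ is holomorphic near $z_0$, then the integral of $u\,\omega(\overline{f}/|f|^2,f)$ over a small sphere around $z_0$ is $m\,u(z_0)$.
\end{itemize}
Note that $u\,\omega(g,f)$ is closed whenever $u,f$ are holomorphic, $g$ is smooth and $\sum g_jf_j=1$. Indeed, $du\wedge df_1\wedge\dots\wedge df_n=0$ for reasons of type. Moreover $dg_1\wedge\dots\wedge dg_n\wedge df_1\wedge\dots\wedge df_n=0$, because $\sum(f_jdg_j+g_jdf_j)=0$ is a non-trivial linear relation between the factors.

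\begin{lem}\label{res}
Let $W$ be a compact neighbourhood of the identity in $H$. There are a compact subgroup $C\subset W$ and a dense set of continuous functions $u\in L^1(H/C)$ with the following property: some $F\in N$ satisfies
\[
F(s)=u(s^{-1}C)\ \text{ for }s\in H,\qquad F(s)=0\ \text{ for }s\in pSp\setminus H.
\]
\end{lem}
\begin{proof}
\emph{Step 1: choice of a vector.} Represent $p\M p$ faithfully and normally on a Hilbert space $\Hs$ in such a way that every normal state is a vector state. The sets $\{s\in pSp:|1-\varphi(s)|<\varepsilon\}$, with $\varphi$ a normal state of $p\M p$, form a neighbourhood base at $p$. To see this, average finitely many states and use the inequality $|1-z|^2\leq2\operatorname{Re}(1-z)$ for $|z|\leq1$. By Proposition \ref{open}, $W$ is a neighbourhood of $p$ in $pSp$. Hence there are $\varepsilon>0$ and a non-empty open set of unit vectors $\xi$ such that
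\begin{equation}\label{gap}
|1-\langle s\xi,\xi\rangle|\geq2\varepsilon\qquad\text{for all }s\in pSp\setminus W.
\end{equation}
Choose $C$ and $H_1$ as in the Gleason--Yamabe theorem, with $C$ so small that this open set meets the space $\Hs^C$ of $C$-fixed vectors. By \eqref{gap}, the kernel of the action of $H_1$ on $\Hs^C$ is contained in $W$. We replace $C$ by this kernel, which does not change $\Hs^C$. Now the connected Lie group $L=H_1/C$ acts faithfully on $\Hs^C$. Let $\mathfrak{l}$ be its Lie algebra and let $n=\dim L$.

If $n=0$, then $C$ is open and closed in $pSp$. By the Shilov idempotent theorem its indicator function is given by an element of $N$. Taking translates, we obtain the lemma for all finitely supported $u$. From now on $n\geq1$.

Choose an analytic unit vector $\xi\in\Hs^C$ in our open set. No non-zero element of $\mathfrak{l}_{\mathbb{C}}$ annihilates all analytic vectors, because $\mathfrak{l}$ acts faithfully by skew-symmetric operators. Replace $\Hs$ by a finite multiple of itself, add finitely many small analytic vectors to $\xi$ as direct summands, and normalise. In this way we can keep \eqref{gap}, with a smaller $\varepsilon$, and arrange that
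\begin{equation}\label{free}
Z\mapsto Z\xi\text{ is injective on }\mathfrak{l}_{\mathbb{C}},\qquad\{s\in pSp:\langle s\xi,\xi\rangle=1\}=C.
\end{equation}
For the second condition, note that the set in question is the stabiliser of $\xi$, which by \eqref{gap} is a compact subgroup of $H$ containing $C$. We may assume that it lies in $H_1$ up to finite index, since $H_1$ is open, and the first condition then shows that $C$ has finite index in it. Thus only finitely many cosets $xC\neq C$ have to be excluded. For $x\in H_1$ this is done by adding one more vector, as $L$ acts faithfully. For $x\notin H_1$ we argue as follows. Let $D$ be the group of all elements of $H$ fixing $\Hs^C$ pointwise. If $x\notin D$, one more vector again excludes $xC$. So it is enough to check that $D=C$. The group $D$ is compact, and the restrictions to $D$ of elements of $N$ form a translation invariant unital algebra separating points. Such an algebra is dense in $C(D)$ unless it omits an irreducible representation; to avoid discussing this possibility we make the initial choices slightly more carefully. Namely, we first fix an open almost connected subgroup $H_0\subset H$ and shrink $W$ so that $W\subset H_0$. For almost connected groups the Gleason--Yamabe theorem provides arbitrarily small compact subgroups $C$ which are normal in $H_0$ and have Lie quotient. We take such a $C$, enlarge it to the kernel of the action of $H_0$ on $\Hs^C$, and let $H_1$ be the preimage of the identity component of $H_0/C$. Then $D\subset W\subset H_0$, so $D=C$, and \eqref{free} is achieved.

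\emph{Step 2: the tube.} The space $X=H/C$ is a disjoint union of copies of $L$. The group $H$ acts on it transitively from the left, and $L$ acts from the right. Give $X$ an $H$-invariant Riemannian metric and the corresponding measure. Let $L_{\mathbb{C}}$ be the simply connected complex group with Lie algebra $\mathfrak{l}_{\mathbb{C}}$, and identify a neighbourhood of the identity in $L$ with a local subgroup of $L_{\mathbb{C}}$. For a small ball $B\subset\mathfrak{l}$ and $x$ near the identity, the map $(x,Y)\mapsto x\exp(iY)$ is a diffeomorphism onto an open subset of $L_{\mathbb{C}}$, and it commutes with small left translations. It therefore induces an $H$-invariant complex structure on $X\times B$.

Let $v$ be an analytic vector of a representation $\pi$ of $L$ on a Banach space. Its orbit map extends holomorphically to a neighbourhood of the identity in $L_{\mathbb{C}}$. Write $v_Y$ for the value at $\exp(iY)$. By the identity theorem the value at $x\exp(iY)$ is $\pi(x)v_Y$. So $(x,Y)\mapsto\pi(x)v_Y$ is holomorphic on $L\times B$, after shrinking $B$.

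We apply this to $\xi$, and to an arbitrary analytic vector $u$ for the right action of $L$ on the Banach space $L^1(X)\cap C_0(X)$. Such vectors $u$ are dense in $L^1(X)$. For $z=(xC,Y)$ put
\[
\xi(z)=x\xi_Y,\qquad u(z)=u_Y(xC).
\]
Both functions are holomorphic on $X\times B$, and $Y\mapsto u_Y\in L^1(X)$ is continuous.

\emph{Step 3: a system with at most one zero.} Given $\zeta_1,\dots,\zeta_n\in\Hs$, define holomorphic maps $\mathbf{f}_j\colon X\times B\to N$ by
\[
\mathbf{f}_j(z)(s)=\langle s\xi(z)-\xi,\zeta_j\rangle\qquad(s\in pSp).
\]
They are equivariant: $\mathbf{f}_j(xz)=R_x\mathbf{f}_j(z)$ for $x\in H$. Write $f^s(z)=(\mathbf{f}_j(z)(s))_{j\leq n}\in\mathbb{C}^n$ and $z_0=(C,0)$.

Take $\zeta_1=\xi$. By \eqref{free}, the function $f^p_1$ does not vanish identically near $z_0$, and the map $z\mapsto\xi(z)$ is an immersion at $z_0$. So there are local coordinates $w_1,\dots,w_n$ at $z_0$ of the form $\langle\xi(z)-\xi,\zeta\rangle$. After a linear change of coordinates, $f_1^p$ does not vanish identically on the $w_1$-axis. Choose $\zeta_2,\dots,\zeta_n$ so that $f^p_j=w_j$ for $j\geq2$. Then $z_0$ is an isolated zero of $f^p$. Let $m\geq 1$ be its multiplicity.

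Let $B_r\subset B$ be the closed ball of a small radius $r$. For $z=(xC,Y)\in X\times B_r$, the number $f_1^s(z)$ differs from $\langle sx\xi,\xi\rangle-1$ by at most $\|\xi_Y-\xi\|$. By \eqref{gap}, for small $r$ we have
\begin{equation}\label{low}
|f^s_1(z)|\geq\varepsilon\qquad\text{unless }sx\in W.
\end{equation}
Suppose that $f^s(z)=0$. Then $sx\in W$, so $s\in H$ and $f^p(sz)=f^s(z)=0$. By \eqref{free} and compactness of $W$, the point $sz$ is as close to $z_0$ as we wish when $r$ is small, uniformly in $s$ and $z$. We can therefore fix $r$ so that, for $s\in pSp$ and $z\in X\times B_r$,
\begin{equation}\label{zero}
f^s(z)=0\iff s\in H\text{ and }z=(s^{-1}C,0).
\end{equation}

\emph{Step 4: the integral.} Let $Y\in\partial B_r$. By \eqref{zero}, the $C$-invariant elements $\mathbf{f}_j(C,Y)\in N$ have no common zero on $pSp$. Hence $\sum_jb_j\mathbf{f}_j(C,Y)=1$ for some $b_j\in N$. Averaging over $C$, we may take the $b_j$ to be $C$-invariant. Approximate them by smooth vectors for the action of $L$, and use a finite partition of unity in the variable $Y$. This gives smooth equivariant maps $\mathbf{b}_j\colon X\times V\to N$, where $V$ is a neighbourhood of $\partial B_r$, such that $\|1-\sum_j\mathbf{b}_j\mathbf{f}_j\|<\frac12$. Put $\mathbf{g}_j=\mathbf{b}_j(\sum_k\mathbf{b}_k\mathbf{f}_k)^{-1}$. These maps are smooth and equivariant, and $\sum_j\mathbf{g}_j\mathbf{f}_j=1$.

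The group $H$ acts transitively on $X$ and isometrically on $N$. So $\mathbf{f}$, $\mathbf{g}$ and their first derivatives are bounded in norm when $Y$ stays in a compact set. Formula \eqref{cf} thus defines a bounded continuous $N$-valued form on $X\times\partial B_r$, and we can set
\[
F=\frac1m\int_{X\times\partial B_r}u\,\omega(\mathbf{g},\mathbf{f})\in N.
\]

Fix $s\in pSp$ and write $g^s(z)=(\mathbf{g}_j(z)(s))_{j\leq n}$. Since $s$ is a character of $N$, the number $mF(s)$ is the integral of $u\,\omega(g^s,f^s)$ over $X\times\partial B_r$. Let $\chi(Y)$ be a smooth function with compact support in $V\setminus\{0\}$ which equals $1$ near $\partial B_r$. Away from the zero of $f^s$ put
\[
g=\chi g^s+(1-\chi)\,\overline{f^s}/|f^s|^2.
\]
Then $\sum g_jf^s_j=1$, so $u\,\omega(g,f^s)$ is closed. By \eqref{low} and \eqref{zero}, the form $\omega(g,f^s)$ is bounded on $X\times B_r$ outside any neighbourhood of the zero of $f^s$, and everywhere if there is no zero. The function $u$ is integrable on $X\times B_r$ and on its boundary. Each component of $X$ is complete, so it carries compactly supported cut-off functions which tend boundedly to $1$ and whose gradients tend uniformly to $0$. Therefore Stokes' theorem applies on each component of $X\times B_r$.

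If $s\notin H$, there is no zero and we get $F(s)=0$. If $s\in H$, then $mF(s)$ is the integral of $u\,\omega(\overline{f^s}/|f^s|^2,f^s)$ over a small sphere around $(s^{-1}C,0)$. This zero has multiplicity $m$, because $f^s(z)=f^p(sz)$. The residue formula gives $F(s)=u(s^{-1}C)$.
\end{proof}

\begin{thm}\label{ac}
Let $p$ be a critical point. For every $u\in\A(H_p)$ there is $F\in\B(G)$ such that for all $s\in S$
\[
F(s)=\begin{cases}u(psp)&\text{if }psp\in H_p,\\0&\text{otherwise.}\end{cases}
\]
\end{thm}
\begin{proof}
Let $I$ be the closed subspace of all $F\in N$ vanishing on $pSp\setminus H$. For $F\in I$, the restriction $F|_H$ belongs to $\B(H)$ and has norm at most $\|F\|$. By Proposition \ref{open}(iii), $F$ as a function on $G$ is the extension by zero of $F|_H\circ\eta_p$. This gives the opposite inequality. So restriction embeds $I$ isometrically into $\B(H)$. It follows that
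\[
E=\{x\mapsto F(x^{-1}):F\in I\}\subset\B(H)
\]
is a closed subspace. It is invariant under left and right translations, and we have to show that it contains $\A(H)$.

Let $w\in\A(H)$ have compact support. Let $W$, $C$ and $u$ be as in Lemma \ref{res}, with $u$ regarded as a function on $H$. Then $u\in E$. The convolution $u*w$ is an integral of right translates of $u$, so it also belongs to $E$. Since $\|u*w\|_{\A(H)}\leq\|u\|_1\|w\|_{\A(H)}$, we get $u*w\in E$ for every $u\in L^1(H/C)$. Take for $u$ a probability density supported in $WC\subset W^2$ and let $W$ shrink. Then $u*w\to w$, so $w\in E$.
\end{proof}

\subsection{Classification of critical points}
We can now describe the critical points in terms of the group $G$ alone.

\begin{thm}\label{class}
\begin{enumerate}[{\normalfont (i)}]
\item For every critical point $p$, the map $\eta_p\colon K_p\to H_p$ is a local completion. The space $X_p$ is the disjoint union of the open sets $H_pg$, where $K_pg$ runs over $K_p\backslash G$.
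\item For every critical point $p$ we have $X_p\subset\overline{G}$.
\item Every local completion $\eta\colon K\to H$ is equivalent to $\eta_p$ for exactly one critical point $p$. The group $H$ is the quotient of an open subgroup of $H_p$ by a compact normal subgroup.
\end{enumerate}
\end{thm}
\begin{proof}
(i) Let $x\in X_p$ and let $V\subset H_p$ be open and non-empty. Take a non-zero $u\in\A(H_p)$ supported in $V$, and let $F$ be given by Theorem \ref{ac}. Then $s\mapsto F(sx^*)$ is a non-zero element of $\B(G)$, so it is non-zero at some $g\in G$. This means that $pgx^*\in V$, and so $pg\in Vx$ by Proposition \ref{open}(ii). Thus $pG$ is dense in $X_p$. Since the $H_p$-orbits are open, and $pg\in H_p$ exactly when $g\in K_p$, both assertions follow.

To prove (ii) and (iii) we attach a critical point to an arbitrary local completion $\eta\colon K\to H$. For $u\in\B(H)$ let $\wt u\in\B(G)$ be the extension of $u\circ\eta$ by zero. The set
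\[
O=\{s\in S:\wt u(s)\neq0\text{ for some }u\in\A(H)\}
\]
is open and invariant under multiplication by $K$ on both sides, and $O\cap G=K$. For $s\in O$ there is a point $\widehat\eta(s)\in H$ with $\wt u(s)=u(\widehat\eta(s))$ for all $u\in\B(H)$. The map $\widehat\eta\colon O\to H$ is continuous. It is proper, because for each compact subset of $H$ some $u\in\A(H)$ equals $1$ on it.

If $k\in O$ is positive, then every positive definite function on $H$ is non-negative at $\widehat\eta(k)$. This forces $\widehat\eta(k)$ to be the identity. So for any fixed state $u_0\in\A(H)$,
\[
\Sigma:=O\cap S_+=\{k\in S_+:\wt{u_0}(k)=1\}.
\]
The last condition says that $k$ acts as the identity on the support of $\wt{u_0}$. By Lemma \ref{least}, $\Sigma$ has a least element $p$, and $\Sigma\cap\overline{G}$ has a least element $q\geq p$. Both are projections, and $p$ is critical because $\Sigma$ is open in $S_+$.

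\emph{We claim that $p=q$.} Let $s\in O$. Since $\eta$ has dense range, $\wt{u_0}(g^{-1}s)\neq0$ for some $g\in K$. The Cauchy--Schwarz inequality gives $\wt{u_0}(s^*s)\neq0$, so $s^*s\in\Sigma$. In the same way $ss^*\in\Sigma$. Conjugation by $K$ preserves $\Sigma\cap\overline{G}$, so $q$ commutes with $K$. Every $s\in O\cap\overline{G}$ is a limit of elements of $K$, so it commutes with $q$, and it satisfies $s^*s\geq q$ and $ss^*\geq q$. Hence the set
\[
H'=O\cap\overline{G}\cap qS
\]
is contained in the closure of $qK$ in $H_q$. It is open in this closure and invariant under the dense subgroup $qK$, so it is the whole closure.

For every state $u\in\B(H)$ we have $\wt u(q)=1$, and hence $\wt u(qs)=\wt u(s)$ for all $s\in S$. In particular $\widehat\eta(qg)=\eta(g)$ for $g\in K$. As $H'$ is closed in $O$, it is a locally compact group, and $\widehat\eta\colon H'\to H$ is a proper homomorphism with dense range. It is therefore a quotient map with compact kernel.

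Now $\eta'\colon K\to H'$, $\eta'(g)=qg$, is again a local completion. By properness $\A(H)\circ\widehat\eta\subset\A(H')$, so the open set attached to $\eta'$ contains $O$, and in particular it contains $p$. Thus $p$ acts on $\B(H')$ as evaluation at the identity. Let $\varphi$ be a normal state with $\varphi(q)=1$. Then $\varphi\mathbf{1}_K$ is the extension by zero of $\varphi|_{H'}\circ\eta'$. Evaluating at $p$ and using $\mathbf{1}_K(p)=1$, we get $\varphi(p)=1$. So $q\leq p$, and the claim is proved.

(ii) If we start from $\eta=\eta_{p}$ for a critical point $p$, then by Theorem \ref{ac}
\[
\Sigma=\{k\in S_+:pkp=p\}=\{k\in S_+:k\geq p\}.
\]
So the construction returns $p$, and the claim shows that $p\in\overline{G}$. Since $pG$ is dense in $X_p$, we get $X_p\subset\overline{G}$.

(iii) Return to a general $\eta$ and its critical point $p$. By (ii), $H'=O\cap H_p$ is an open subgroup of $H_p$. The equality $\wt u(pg)=\wt u(g)$ shows that $\eta_p^{-1}(H')=K$. For a compact neighbourhood $U$ of the identity in $H$, the set $U'=H'\cap\widehat\eta^{-1}(U)$ is a compact neighbourhood of the identity in $H_p$, and $\eta^{-1}(U)=\eta_p^{-1}(U')$. So $\eta$ is equivalent to $\eta_p$.

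For uniqueness, suppose that $\eta_p$ and $\eta_{p'}$ are equivalent. Let $U\subset H_p$ and $U'\subset H_{p'}$ be compact neighbourhoods of the identities. By (ii) and Proposition \ref{open}, $p'$ lies in the closure of $\eta_{p'}^{-1}(U')$. Hence $p'=sg$ for some $g\in G$ and some $s$ in the closure of $\eta_p^{-1}(U)$. Then $ps\in U$, so $p\leq ss^*=p'$. By symmetry $p=p'$.
\end{proof}

Combining this with Theorem \ref{top} for $J=S$, we obtain the main result.

\begin{thm}\label{main}
Let $G$ be a locally compact group. The maps $\eta_p\colon K_p\to H_p$, with $p$ critical, form a system of representatives for the equivalence classes of local completions of $G$, and for every $n\geq0$
\[
\Hc^n\big(\triangle(\B(G))\big)\simeq\bigoplus_{p\text{ critical}}\ \bigoplus_{K_p\backslash G}\Hc^n_c(H_p).
\]
\end{thm}

\begin{rem}
If $G$ is Abelian or connected, then $K_p=G$ for all $p$ and the inner sum disappears. In the Abelian case we recover Taylor's theorems. Also, $\overline{G}$ lies in the Shilov boundary of $\B(G)$, because $\A(G)$ is a regular ideal. So by Theorem \ref{class}(ii) the Shilov boundary contains every character $s$ for which $ss^*$ is critical. The case of unitary $s$ is the criterion given in \cite[Section 5]{ow}.
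\end{rem}

\section{Invertible elements}\label{inv}
In this section we read off what Theorem \ref{main} says in low degrees.

In degree zero, $\Hc^0_c(X_p)$ is generated by the indicator functions of the sets $Cg$, where $C$ is a compact open subgroup of $H_p$ and $g\in G$. The corresponding function on $G$ is the indicator function of the coset $\eta_p^{-1}(C)g$. So every idempotent of $\B(G)$ is an integer combination of indicator functions of open cosets. This is Host's theorem \cite{ho}. In degree one the following functions take the place of cosets.

\begin{de}
Let $K\subset G$ be an open subgroup and let $g\in G$. Let $\theta$ be either a continuous homomorphism $K\to\mathbb{T}$, or the function $(\alpha-i)/(\alpha+i)$ for a continuous homomorphism $\alpha\colon K\to\mathbb{R}$. The function equal to $\theta(xg^{-1})$ for $x\in Kg$ and to $1$ elsewhere is called an \textbf{elementary factor}.
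\end{de}
Since $1/(t+i)\in\A(\mathbb{R})$, elementary factors belong to $\B(G)$. They have modulus one, and their inverses are again elementary factors.

\begin{thm}\label{fact}
Let $G$ be a locally compact group. A function $f$ is an invertible element of $\B(G)$ if and only if
\[
f=e^{h}f_1\cdots f_m
\]
for some $h\in\B(G)$ and some elementary factors $f_1,\dots,f_m$.
\end{thm}
\begin{proof}
Recall that $\Hc^1(S)$ is the group of homotopy classes of maps $S\to\mathbb{C}\setminus\{0\}$. By the Arens--Royden theorem \cite[Section III.7]{ga}, an invertible element of a commutative unital Banach algebra is an exponential if and only if the class of its Gelfand transform is zero. In view of Theorem \ref{top}, it suffices to show that every class in $\varepsilon_p(\Hc^1_c(X_p))$ is a sum of classes of elementary factors.

A class in $\Hc^1_c(X_p)$ is represented by a continuous map $X_p\to\mathbb{T}$ equal to $1$ off a compact set. This map is uniformly close to its left average over any sufficiently small compact subgroup $C\subset H_p$. So we may assume that it is $C$-invariant, where $C$ is normal in an open subgroup $H_1\subset H_p$ and $L=H_1/C$ is a connected Lie group. Since $pG$ is dense in $X_p$, the space $X_p$ is a disjoint union of open sets $H_1g$ with $g\in G$. Our class is therefore a finite sum of classes, each supported on one set $H_1g$ and pulled back from $\Hc^1_c(L)$.

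Let $L_0$ be a maximal compact subgroup of $L$. It is connected, $L/L_0$ is diffeomorphic to some $\mathbb{R}^d$, and $L$ is homeomorphic to $L_0\times\mathbb{R}^d$. Hence $\Hc^1_c(L)\simeq\Hc^{1-d}(L_0)$. There are three cases.
\begin{itemize}
\item If $d\geq2$, this group is zero.
\item If $d=0$, then $L$ is compact, and every class is represented by a character $\theta$ of $L$.
\item If $d=1$, then $L$ acts transitively on the line $L/L_0$, preserving a complete Riemannian metric. Being connected, it acts by translations. This gives a surjective homomorphism $\alpha\colon L\to\mathbb{R}$ with kernel $L_0$, and $\Hc^1_c(L)\simeq\mathbb{Z}$ is generated by $\theta=(\alpha-i)/(\alpha+i)$.
\end{itemize}
In the last two cases $\theta-1\in\A(L)$. Lift this function to $H_1$ and extend it by zero to $u\in\A(H_p)$. Let $F$ be given by Theorem \ref{ac}. By Proposition \ref{open}(ii), the function $s\mapsto1+F(sg^{-1})$ on $S$ represents the image under $\varepsilon_p$ of the class of $\theta$ on $H_1g$. Its restriction to $G$ is an elementary factor, with $K=\eta_p^{-1}(H_1)$.
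\end{proof}

When the Wiener--Pitt phenomenon occurs, a positive function $f\in\B(G)$ bounded away from zero may have no logarithm in $\B(G)$, since it need not be invertible. The first part of the next result shows that this is the only obstruction.

\begin{cor}
Let $f$ be an invertible element of $\B(G)$.
\begin{enumerate}[{\normalfont (i)}]
\item The functions $\log|f|$, $|f|$ and $f/|f|$ belong to $\B(G)$.
\item If $G$ is connected, then $f$ is the product of an exponential and an invertible element of $\B(G/\overline{[G,G]})$.
\item If $G$ is connected and topologically perfect, or if $G$ has finite exponent, then $f$ has a logarithm in $\B(G)$.
\end{enumerate}
\end{cor}
\begin{proof}
In Theorem \ref{fact} we have $\log|f|=\operatorname{Re}h\in\B(G)$, which gives (i). For connected $G$ the only open subgroup is $G$, so elementary factors come from the abelianisation. This proves (ii) and the first half of (iii). If $G$ has finite exponent, every elementary factor takes finitely many values. A suitable polynomial in this factor is then a logarithm of it.
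\end{proof}

We finish with the ideal $\B_0(G)=\B(G)\cap C_0(G)$. For a discrete group with an infinite Abelian subgroup, its Gelfand space contains continuum many disjoint open sets \cite[Section 2]{ow}. The extra points contribute nothing to cohomology.

\begin{cor}
For every locally compact group $G$, the open inclusion $G\subset\triangle(\B_0(G))$ induces isomorphisms $\Hc^n_c(G)\simeq\Hc^n_c(\triangle(\B_0(G)))$ for all $n$.
\end{cor}
\begin{proof}
Let $J$ be the set of characters vanishing on $\B_0(G)$, so that $\triangle(\B_0(G))=S\setminus J$. Since $\B_0(G)$ is translation invariant, $J$ is an ideal. The group $G$ is open in $S$ and its only positive element is $1$, so $1$ is critical. By Theorem \ref{class}(i) we have $X_1=G$. Every other critical point lies in $\overline{G}\setminus G\subset J$, by Theorem \ref{class}(ii). Theorem \ref{top} now shows that restriction $\Hc^n(S)\to\Hc^n(J)$ is surjective in all degrees, and that $\varepsilon_1$ maps $\Hc^n_c(G)$ isomorphically onto its kernel. By (C3) this kernel is $\Hc^n_c(S\setminus J)$.
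\end{proof}

\section{Concluding remarks and open problems}
\begin{enumerate}
\item Theorem \ref{class} bears on the question of which groups exhibit the Wiener--Pitt phenomenon. Suppose that every element of $S_+$ is a limit of critical points below it. Then every $s\in S$ is a limit of elements $ps\in X_p$, so $S=\overline{G}$ and the phenomenon does not occur. Suppose instead that some $h\in S_+$ is not a projection. Then $z\mapsto f(h^z)$ is a non-constant holomorphic function for some real-valued $f\in\B(G)$, so $f$ has non-real spectrum and the phenomenon occurs. We do not know whether some group falls into neither case.
\item The proof of Theorem \ref{top} works for any Abelian coefficient group. However, the induction needs a degree in which all groups vanish, so it does not apply to $K$-theory. Is $K_*(\B(G))$ the direct sum of the groups $K_*(C_0(X_p))$?
\item Our use of Zorn's lemma gives no estimates. Can the number of elementary factors in Theorem \ref{fact} be bounded in terms of $\|f\|\,\|f^{-1}\|$, independently of $G$?
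\end{enumerate}

\end{document}
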